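\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, amsfonts}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{exam}[subsection]{Example}
\newtheorem{ques}[subsection]{Question}

\newcommand\FF{\mathbb{F}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Des{\operatorname{Des}}
\newcommand\pr{\operatorname{pr}}
\newcommand\rk{\operatorname{rk}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\gr{\operatorname{gr}}
\newcommand\Sal{\operatorname{Sal}}
\newcommand\un{\underline}
\newcommand\e{\epsilon}
\newcommand\om{\omega}
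\newcommand\Ga{\Gamma}
\newcommand\De{\Delta}
\newcommand\pa{\partial}
\newcommand\nest[1]{\langle #1\rangle}
\newcommand\cohog[2]{\textup{H}^{#1}({#2})}

\title[Higher signs of all ranks]{Higher signs of all ranks and the mod 2 cohomology of Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F55, 20J06}

\begin{document}

\begin{abstract}
We attach a cocycle to every flag of finite standard parabolic subgroups of a Coxeter group and characterize it by a vanishing condition; flags of rank one give Yun's higher signs. We then decompose the mod 2 cohomology of an arbitrary Coxeter group in all degrees. For a finite Coxeter group, an explicit set of the new signs is a basis.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Let $(W,S)$ be a Coxeter system, possibly of infinite rank, and let $|w|$ be the length of $w\in W$. A cocycle on $W$ is \emph{collapsing} if it vanishes at $(x_1,\dots,x_n)$ as soon as $|x_ix_{i+1}|=|x_i|+|x_{i+1}|$ for some $i$. Yun \cite[Theorem 1.1]{Y} proved that exactly one collapsing $n$-cocycle $\e^W_n$, with values in $\ZZ$ for even $n$ and in $\FF_2$ for odd $n$, takes the value $1$ at $(s,\dots,s)$ for all $s\in S$. These higher signs are built from single reflections, and they reach only a small part of the cohomology of $W$. We extend Yun's theorem to parabolic subgroups of every rank, under a weaker vanishing condition, and we determine how much of $\cohog{*}{W,\FF_2}$ the resulting cocycles span.

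A \emph{flag} is a chain $\om=(K_1\supset\cdots\supset K_d)$ of nontrivial finite parabolic subgroups; repetitions and $d=0$ are allowed. Its \emph{degree} is $\sum_i\rk K_i$. It is \emph{standard} if each $K_i$ is generated by a subset $\Ga_i\subset S$, and we then write it as $\Ga=(\Ga_1\supset\cdots\supset\Ga_d)$.

Fix a total order on $S$. In \S\ref{ss:not} we attach to each standard flag $\Ga$ of degree $n$ an explicit tuple $\un x(\Ga)\in W^n$, a ring $k_\Ga\in\{\ZZ,\FF_2\}$, and orientation signs $\sgn(\Ga,\De)=\pm1\in k_\Ga$. We also define \emph{collapsible} tuples, which are among those at which a collapsing cocycle vanishes.

\begin{theorem}\label{th:sign}
For every standard flag $\Ga$ of degree $n\ge1$, exactly one cocycle $\e_\Ga\in Z^n(W,k_\Ga)$ has the following properties.
\begin{enumerate}
\item It vanishes at all collapsible tuples.
\item For each standard flag $\De$ of degree $n$, its value at $\un x(\De)$ is $\sgn(\Ga,\De)$ if $\De$ is conjugate to $\Ga$, and $0$ otherwise.
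\end{enumerate}
Yun's cocycle $\e_n^W$ is the sum of the $\e_{(\{s\},\dots,\{s\})}$, with one $s\in S$ taken from each conjugacy class of reflections.
\end{theorem}

Call $\om$ a \emph{$2$-flag} if each $K_i$ is the parabolic closure of a $2$-subgroup that normalizes $K_{i+1},\dots,K_d$. Let $N_\om$ be the common normalizer of the $K_i$ in $W$, and let $\pi_\om$ be its quotient by the subgroup generated by all elements of finite order. Put $\e_\emptyset=1$.

\begin{theorem}\label{th:coh}
For every Coxeter group $W$ and every $n\ge0$ there is a canonical isomorphism
\begin{equation}\label{main}
\cohog{n}{W,\FF_2}\cong\prod_{\om}\cohog{n-\deg\om}{\pi_\om,\FF_2},
\end{equation}
where $\om$ runs over the conjugacy classes of $2$-flags. For a standard $2$-flag $\Ga$, the class of $\e_\Ga$ mod $2$ corresponds to $1\in\cohog{0}{\pi_\Ga,\FF_2}$. Each $\pi_\om$ has an explicit classifying complex $Y_\om$, which is finite if $S$ is finite.

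In particular, if $W$ is finite, the signs $\e_\Ga$, one for each conjugacy class of $2$-flags, give a basis of $\cohog{*}{W,\FF_2}$.
\end{theorem}

Theorem \ref{th:sign} follows from a classification of the cocycles satisfying (1) with arbitrary coefficients (Theorem \ref{th:univ}); every cohomology class contains such a cocycle. Theorem \ref{th:coh} is proved in \S\S\ref{s:stab}--\ref{s:coh}. In \S\ref{s:ex} we derive Poincar\'e series and a consequence for Artin groups.

For general $W$ of finite rank, the integral homology was computed in degree $2$ by Howlett \cite{H2} and in degree $3$ by Boyd \cite{Boy}. The mod $2$ cohomology is known in all degrees for right-angled groups \cite{DJ}, symmetric groups \cite{N}, and types $B$ and $D$ \cite{G}; see also \cite{Sw} on the finite case. The closest precedent for our basis is the family of symmetrized Fox--Neuwirth cocycles of Vassiliev \cite{V} and Giusti--Sinha \cite{GS} in type $A$. We know of no earlier formula for all $W$ in all degrees. Our main tool is the resolution of De Concini and Salvetti \cite{DS}.

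The isomorphism \eqref{main} is additive, and we do not treat odd torsion. We leave the following open.

\begin{ques}
How are cup products and the Bockstein spectral sequence expressed in terms of \eqref{main}?
\end{ques}

\subsection{Notation}\label{ss:not}
For $J\subset S$ let $W_J$ be the subgroup it generates. If $W_J$ is finite, $J$ is \emph{spherical} and $w_J$ is the longest element of $W_J$. The set $\Des(w)=\{s\in S:|ws|<|w|\}$ is always spherical. Every flag is conjugate to a standard one. We put $\Ga_0=S$, and $K_i=1$, $\Ga_i=\emptyset$ for $i>d$.

Let $\Ga$ be a nonempty standard flag, $J=\Ga_d$ its last term, and $s=\min J$. Let $\Ga^-$ be obtained by removing $s$ from the last term, which is deleted if it becomes empty. Put
\[
y_\Ga=w_Jw_{J-s},\qquad \un x(\Ga)=(y_\Ga,\un x(\Ga^-)),\qquad \un x(\emptyset)=(\,).
\]
An element $x\in W$ is \emph{$\Ga$-reduced} if $\Des(xw_J)\cap\Ga_{d-1}$ contains $J$ and has least element $s$. Such an $x$ is the shortest element of $xW_J$. Only $1$ is $\emptyset$-reduced. A tuple $(x_1,\dots,x_n)$ is \emph{collapsible} if, for some $1\le i\le n$ and some $\Ga$, we have $(x_{i+1},\dots,x_n)=\un x(\Ga)$ and $x_i$ is $\Ga$-reduced.

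Let $V$ be the geometric representation, with simple roots $\alpha_s$. The roots of a finite parabolic subgroup $K$ span a Euclidean space $V_K$ of dimension $\rk K$. Put $V_\om=\bigoplus_iV_{K_i}$. Let $o_\Ga$ be the orientation of $V_\Ga$ given by the simple roots of $\Ga_d$ in increasing order, followed by those of $\Ga_{d-1}$, and so on. Put $k_\Ga=\ZZ$ if $N_\Ga$ preserves $o_\Ga$, and $k_\Ga=\FF_2$ otherwise. If $g$ conjugates the flag $\Ga$ to $\De$, the formula $go_\Ga=\sgn(\Ga,\De)o_\De$ defines $\sgn(\Ga,\De)\in k_\Ga$ independently of $g$.

A superscript denotes fixed points. ``Sylow'' always refers to the prime $2$. The trivial group counts as a reflection group.

\section{Universal weakly collapsing cocycle}

\begin{defn}
Let $A$ be a $\ZZ[W]$-module. A cocycle in $Z^n(W,A)$ is \emph{weakly collapsing} if it vanishes at all collapsible tuples.
\end{defn}

Collapsing cocycles are weakly collapsing. Indeed, if $i<n$ in the definition of a collapsible tuple, then $x_{i+1}\in W_{\Ga_d}$ and $x_i$ is shortest in $x_iW_{\Ga_d}$, so their lengths add. If $i=n$, then $x_n=1$; for $n=1$, recall that every $1$-cocycle vanishes at $1$.

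\begin{exam}
For $n=2$, the collapsible pairs are the $(x,1)$ and the $(x,s)$ with $s=\min\Des(xs)$. The latter are the edges of a spanning tree of the Cayley graph. The tuples $\un x(\De)$ are the $(s,s)$ and the $(w_{\{s,t\}}t,t)$ with $s<t$ and $\{s,t\}$ spherical.
\end{exam}

\subsection{Cells and projections}\label{ss:cells}
The cells of the Davis complex $\Sigma$ are the cosets $c=xW_J$ with $J$ spherical. The stabilizer of $c$ is $W_c=xW_Jx^{-1}$. We identify $c$ with the polytope in $V_{W_c}$ having vertex set $xW_J\rho_J$, where $\rho_J\in V_{W_J}$ satisfies $(\rho_J,\alpha_s)=1$ for $s\in J$. For $u\in W$, let $\pr_c(u)$ be the element of $c$ nearest to $u$. It is the unique element of $c$ on the same side as $u$ of every wall of $W_c$. We use the following standard facts (see \cite[Ch.~7, 12]{D} and \cite[\S5.3]{AB}).
\begin{enumerate}
\item[(a)] A facet $f$ of $c$ has an outward normal $\nu_f\in V_{W_c}$ orthogonal to $V_{W_f}$. Exactly one other facet, the \emph{opposite} of $f$, has the same stabilizer. Its outward normal is $-\nu_f$.
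\item[(b)] Only walls of $W_c$ separate elements of $c$.
\item[(c)] If $W_b\subset W_c$, then $\pr_c$ maps the cell $b$ isomorphically onto a face of $c$, preserving the stabilizers of all its faces and the outward normals of its facets.
\item[(d)] For a finite parabolic subgroup $K$, the complex $\Sigma^K$ is connected. Its cells are the polytopes $c^K$ with $W_c\supset K$, and $\dim c^K=\dim c-\rk K$.
\end{enumerate}

\subsection{Nests}
A \emph{nest} is a pair $\nest{x,\Ga}$, where $x\in W$ is called the base point and $\Ga$ is a standard flag. Its cells are $c_i=xW_{\Ga_i}$ for $i\ge1$, its flag $\om$ has terms $K_i=W_{c_i}$, and its degree is $\deg\Ga$. A nest is determined by $x$ and $\om$.

Let $1\le i\le d$ and let $f$ be a facet of $c_i$ with $W_f\supset K_{i+1}$. The corresponding \emph{face of level $i$} is the nest with base point $\pr_f(x)$ and cells
\[
c_1,\dots,c_{i-1},\ f,\ \pr_f(c_{i+1}),\ \pr_f(c_{i+2}),\dots
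\]
Its flag is $\om$ with $K_i$ replaced by $W_f$. In coordinates, $f=x\beta W_{\Ga_i-t}$, where $t\in\Ga_i$ and $\beta\in W_{\Ga_i}$ is shortest in $\beta W_{\Ga_i-t}$, and the face is
\begin{equation}\label{face}
\nest{x\beta,\Ga'},\qquad \Ga'_j=\Ga_j\ (j<i),\quad \Ga'_i=\Ga_i-t,\quad \Ga'_j=\beta^{-1}\Ga_j\beta\ (j>i).
\end{equation}

An orientation of a nest is an orientation $o$ of $V_\om$ (a sign, if $\om$ is empty). It induces an orientation $o'$ of each face by $o=\nu_f\wedge o'$, with $\nu_f$ placed in the $i$th summand. Let $P_n$ be the abelian group generated by the oriented nests of degree $n$, with reversal of orientation acting by $-1$. Let $\pa$ send an oriented nest to the sum of its faces. The $\ZZ[W]$-module $P_n$ is free on the elements
\[
e_\Ga=(-1)^{\kappa(\Ga)}(\nest{1,\Ga},o_\Ga),\qquad \kappa(\Ga)=\sum_i i\,|w_{\Ga_i}|,\qquad \deg\Ga=n.
\]
Up to sign conventions, $P$ is the complex of De Concini and Salvetti (\cite{DS}; see also \cite[\S2.5]{MSV}). We prove directly what we need about it.

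\begin{prop}
We have $\pa^2=0$.
\end{prop}
\begin{proof}
Two successive faces of the same level $i$ lead to a face $e$ of $c_i$ of codimension $2$. It lies in two facets. Both routes end at the base point $\pr_e(x)$, with opposite orientations.

Now let $i<j$. Take first a face of level $j$, given by a facet $g$ of $c_j$, and then one of level $i$, given by a facet $f$ of $c_i$. If $W_f\supset K_{i+1}$, we may instead use first $f$ and then $\pr_f(g)$. Both routes end at the element of $\pr_f(g)$ on the same side as $x$ of all walls of $W_g$. They use the same normals in opposite orders, so they cancel. By (c), this accounts for all terms in which level $i$ is used first.

In the remaining terms, $j=i+1$ and $W_f$ contains $W_g$ but not $K_j$. The parabolic subgroup $W_f\cap K_j$ then equals $W_g$, by comparison of ranks. Let $g'$ be opposite to $g$. A wall separating $\pr_g(x)$ from $\pr_{g'}(x)$ belongs to $K_j$ but not to $W_g$, hence not to $W_f$. So $\pr_f\pr_g(x)=\pr_f\pr_{g'}(x)$. Since $\nu_{g'}=-\nu_g$, the terms for $g$ and $g'$ cancel.
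\end{proof}

Let $B$ be the unnormalized bar resolution of $\ZZ$ over $\ZZ[W]$.

\begin{theorem}\label{th:univ}
The complex $P$ is a free resolution of $\ZZ$. There is a map of resolutions $\phi:B\to P$ with $\phi[\un x(\Ga)]=e_\Ga$ such that, for every $\ZZ[W]$-module $A$, composition with $\phi$ is a bijection
\[
\Hom_W(P_n/\pa P_{n+1},A)\longrightarrow\{\text{weakly collapsing cocycles in }Z^n(W,A)\}.
\]
In particular, every class in $\cohog{n}{W,A}$ contains a weakly collapsing cocycle, and such a cocycle is determined by its values at the tuples $\un x(\Ga)$.
\end{theorem}

The method is that of collapsing schemes \cite{Bro}. For flags with one term, it parallels the treatment of Artin monoids in \cite{Sq,Oz}. A related appearance of standard flags is in the magnitude homology of finite and affine Coxeter groups \cite{K}.

Call $\nest{x,\Ga}$ \emph{reduced} if $x$ is $\Ga$-reduced. All nests $\nest{1,\Ga}$ are reduced. For a reduced nest $b=\nest{x,\Ga}$ of positive degree put $m(b)=\nest{xy_\Ga,\Ga^-}$, a face of level $d$.

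\begin{lemma}\label{l:match}
The map $m$ is a bijection from the reduced nests of degree $n+1$ to the non-reduced nests of degree $n$.
\end{lemma}
\begin{proof}
Let $\nest{u,\De}$ be non-reduced, where $\De$ has $e\ge0$ terms, and put $I=\De_e$.

Suppose first that $\Des(u)\cap I\ne\emptyset$, which always holds if $e=0$. Let $s$ be the least element of this set and let $\Ga$ be $\De$ followed by $\{s\}$. Then $\nest{us,\Ga}$ is reduced and maps to $\nest{u,\De}$.

Otherwise $z=uw_I$ satisfies $I\subset\Des(z)$, and the least element $s$ of $\Des(z)\cap\De_{e-1}$ is smaller than $\min I$. The set $J=I\cup\{s\}\subset\Des(z)$ is spherical. Let $\Ga$ be $\De$ with its last term replaced by $J$. Then $\nest{zw_J,\Ga}$ is reduced and maps to $\nest{u,\De}$.

Conversely, let $b=\nest{x,\Ga}$ be reduced. Then $m(b)$ is non-reduced, of the first kind if $\#\Ga_d=1$ and of the second kind otherwise. In both cases the construction returns $b$.
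\end{proof}

Let $U_n\subset P_n$ be the subgroup spanned by the reduced nests.

\begin{lemma}\label{l:split}
\begin{enumerate}
\item For $n\ge0$, $\pa$ is injective on $U_{n+1}$ and $P_n=U_n\oplus\pa U_{n+1}$.
\item If $\deg\Ga=n+1$, then $\pa e_\Ga\equiv y_\Ga e_{\Ga^-}$ modulo $U_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Compare nests $\nest{u,\De}$ of degree $n$ first by the lexicographic order on $(\#\De_1,\#\De_2,\dots)$, and then by the weight $|u|+\sum_i|w_{\De_i}|$. There is no infinite strictly decreasing sequence.

Let $b=\nest{x,\Ga}$ be reduced of degree $n+1$, with $J=\Ga_d$ and $s=\min J$. Its faces of level less than $d$ are lexicographically smaller than $m(b)$. A face \eqref{face} of level $d$ has weight
\[
|x|+|\beta w_{J-t}|+\sum_{i<d}|w_{\Ga_i}|,
\]
so it is smaller than $m(b)$ unless $\beta w_{J-t}=w_J$. In that case it is $m(b)$ if $t=s$, and it is reduced if $t\ne s$. By Lemma \ref{l:match}, the map $\pa:U_{n+1}\to P_n/U_n$ is therefore triangular with diagonal entries $\pm1$, hence bijective.

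(2) Take $x=1$. We check that every face other than $m(b)$ is reduced. At a level $i<d$, the element $\beta$ is shortest in $\beta W_{\Ga'_i}$ and $\Ga'_{d-1}\subset\Ga'_i$, so $\Des(\beta w_{\Ga'_d})\cap\Ga'_{d-1}=\Ga'_d$. At level $d$, we may assume by the above that $\beta w_{J-t}\ne w_J$. This element then has descent set $J-t$, which suffices if $J\ne\{t\}$. If $J=\{t\}$, the face is $\nest{1,\Ga^-}$.

It remains to find the sign. The outward normal $\nu$ of the facet $W_{J-s}$ of $W_J$ is a fundamental weight and has positive $\alpha_s$-coordinate, so $\nu\wedge o_{\Ga^-}=o_\Ga$. The facet defining $m(b)$ has normal $y_\Ga\nu$, and
\[
y_\Ga\nu\wedge y_\Ga o_{\Ga^-}=y_\Ga o_\Ga=(-1)^{d|y_\Ga|}o_\Ga.
\]
Since $\kappa(\Ga)-\kappa(\Ga^-)=d|y_\Ga|$, the sign is $+1$.
\end{proof}

\subsection{Proof of Theorem \ref{th:univ}}
Define an additive map $h:P_n\to P_{n+1}$ by $h(U_n)=0$ and $h\pa u=u$ for $u\in U_{n+1}$. By Lemma \ref{l:split}(1), $h$ contracts $P$ onto $\ZZ e_\emptyset$, so $P$ is a resolution. Let $\sigma(x_0[x_1|\cdots|x_n])=[x_0|\cdots|x_n]$ be the usual contraction of $B$. Define $\phi$, $W$-linearly, by
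\begin{equation}\label{phi}
\phi[\,]=e_\emptyset,\qquad \phi[x_1|\cdots|x_n]=h(x_1\phi[x_2|\cdots|x_n]).
\end{equation}
Then $\phi\sigma=h\phi$, and induction on the degree shows that $\phi$ is a chain map. Lemma \ref{l:split}(2) gives, again by induction,
\[
\phi[\un x(\Ga)]=h(y_\Ga e_{\Ga^-})=h\pa e_\Ga=e_\Ga.
\]
Since $h(xe_\Ga)=0$ for $\Ga$-reduced $x$, the map $\phi$ kills all collapsible tuples.

Let $B^{\mathrm{col}}$ be the $\ZZ[W]$-span of the collapsible tuples and $B'=B^{\mathrm{col}}+\pa B^{\mathrm{col}}$. Adding an entry on the left preserves collapsibility, so $\sigma B^{\mathrm{col}}\subset B^{\mathrm{col}}$. The identity $\sigma\pa=1-\pa\sigma$ in positive degrees then gives $\sigma B'\subset B'$.

We claim that $\phi$ induces an isomorphism $B/B'\to P$. This is clear in degree $0$; assume it in degree $n$. By Lemma \ref{l:split}(1), $B_n/B_n'$ is additively generated by elements $x[\un x(\De)]$ and $\pa(x[\un x(\Ga)])$, where $\nest{x,\De}$ and $\nest{x,\Ga}$ are reduced. The map $\sigma$ sends the former to collapsible tuples. It sends the latter to
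\[
x[\un x(\Ga)]-\pa[x|\un x(\Ga)]\equiv x[\un x(\Ga)]\pmod{B'}.
\]
As $\sigma B_n$ generates the module $B_{n+1}$, the $[\un x(\Ga)]$ generate $B_{n+1}/B'_{n+1}$. They map to a basis of $P_{n+1}$, which proves the claim.

A cocycle is weakly collapsing exactly when it vanishes on $B'$. This gives the bijection. The last assertion follows because a map of free resolutions induces an isomorphism in cohomology. \qed

\section{Higher signs of all ranks}\label{s:signs}

\begin{defn}
Let $\Ga$ be a standard flag of degree $n$.
\begin{enumerate}
\item Let $M_\Ga$ be the abelian group generated by symbols $[\om,o]$, with $\om$ conjugate to $\Ga$ and $o$ an orientation of $V_\om$, subject to $[\om,-o]=-[\om,o]$. It is a $\ZZ[W]$-module.
\item Let $z_\Ga:P_n\to M_\Ga$ send an oriented nest to its oriented flag if that flag is conjugate to $\Ga$, and to $0$ otherwise. Put $Z_\Ga=z_\Ga\phi$.
\item The group of coinvariants of $M_\Ga$ is $k_\Ga$, generated by the image of $z_\Ga(e_\Ga)$. Let $\chi_\Ga:M_\Ga\to k_\Ga$ be the resulting map and put $\e_\Ga=\chi_\Ga Z_\Ga$.
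\end{enumerate}
\end{defn}

\subsection{Proof of Theorem \ref{th:sign}}
Opposite facets give faces with the same flag and opposite orientations, so $z_\Ga\pa=0$. By Theorem \ref{th:univ}, $Z_\Ga$ and $\e_\Ga$ are weakly collapsing cocycles, and $\e_\Ga(\un x(\De))=\chi_\Ga z_\Ga(e_\De)$. Conjugate flags have the same $\kappa$, because $|w_J|$ is the number of reflections in $W_J$. This gives (2). Uniqueness is part of Theorem \ref{th:univ}.

For $\Ga=(\{s\},\dots,\{s\})$ we have $\un x(\Ga)=(s,\dots,s)$ and $V_\Ga=(\RR\alpha_s)^n$. Thus $k_\Ga=\ZZ$ exactly when $n$ is even, and all $\sgn(\Ga,\De)$ equal $1$. Yun's cocycle is weakly collapsing. It vanishes at $\un x(\De)$ if $\#\De_1\ge2$, since this tuple ends with a pair $(w_{\{s,t\}}t,t)$ whose lengths add. It therefore agrees with the stated sum at every $\un x(\De)$, and so everywhere. \qed

\medskip
The universal property in \cite[\S2]{Y} also extends. The hypothesis $n\ge2$ made there becomes a condition on repetitions.

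\begin{prop}
Suppose that every term of $\Ga$ occurs at least twice. Let $\zeta\in Z^n(W,A)$ be weakly collapsing and vanish at $\un x(\De)$ for all $\De$ not conjugate to $\Ga$. Then $\zeta=aZ_\Ga$ for a unique $a\in\Hom_W(M_\Ga,A)$.
\end{prop}
\begin{proof}
Write $\zeta=F\phi$ with $F\pa=0$. Then $F$ vanishes on nests whose flag is not conjugate to $\Ga$. As $z_\Ga$ is onto, it suffices to show that $F$ is constant on the nests with a given oriented flag $(\om,o)$ conjugate to $\Ga$. We show, by descending induction on $i\le d+2$, that its value depends only on $c_1,\dots,c_{i-1}$. The case $i=d+2$ is trivial.

Fix $c_1,\dots,c_{i-1}$. If $i>1$ and $K_i=K_{i-1}$, then $c_i$ is determined. Otherwise $K_{i+1}=K_i$. The choices for $c_i$ are the vertices of the connected complex $c_{i-1}^{K_i}$, where $c_0=\Sigma$. Two adjacent choices are opposite facets $c_i,c'_i$ of a cell $b$. Replace $c_i$ by $b$ to get a nest of degree $n+1$. Only its faces of level $i$ have the same sequence of ranks as $\om$. Since $K_{i+1}=K_i$, there are just two of them, given by $c_i$ and $c_i'$. They have flag $\om$ and opposite orientations, so $F\pa=0$ completes the induction.
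\end{proof}

\begin{remark}
The class of $\e_\Ga$ mod $2$ is independent of the order on $S$, since $\chi_\Ga z_\Ga$ mod $2$ is. For cocycles, some choice is unavoidable. Let $S=\{s,t\}$ with $st=ts$, and let $\Ga=(S)$. Every $\zeta$ cohomologous to $\e_\Ga$ satisfies $\zeta(s,t)+\zeta(t,s)=1$, so none is invariant under the exchange of $s$ and $t$.
\end{remark}

\section{Stabilizers of $2$-flags}\label{s:stab}

The normalizer of a parabolic subgroup need not act on its fixed space as a reflection group \cite{H1}. We show that it does for parabolic closures of $2$-subgroups. In the next two statements, $G$ is a finite reflection group on a Euclidean space $X$. Recall that the stabilizer $G_v$ of any $v\in X$ is a reflection group.

The first statement is known from type-by-type arguments: see Serre \cite[Th\'eor\`emes 1.1, 2.9]{Se}, who notes that it also follows from \cite{H1}. We give a uniform proof.

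\begin{lemma}\label{l:inv}
If $t\in G$ is an involution, then $C_G(t)$ acts on $X^t$ as a reflection group.
\end{lemma}
\begin{proof}
Let $G^+$ be generated by the reflections of $G$ whose roots lie in $X^t$. It is normal in $C_G(t)$. Choose an open chamber of $G^+$ in $X^t$, and a point $v$ in it that is fixed by the stabilizer of the chamber in $C_G(t)$. Then $C_G(t)=G^+\cdot C_{G_v}(t)$ and $t\in G_v$.

No root of $G_v$ lies in $X^t$, so the $(-1)$-eigenspace of $t$ meets an open chamber of $G_v$. For the corresponding simple reflections, $t$ is the longest element of $G_v$. It permutes them by conjugation. The descent set of an element of $C_{G_v}(t)$ is a union of orbits $I$ of this permutation. By induction on length, $C_{G_v}(t)$ is generated by the elements $w_I$.

Let $X_I$ be spanned by the simple roots of $I$. On $X_I$, $t$ is minus the permutation of these roots, so $\dim(X^t\cap X_I)=\#I-1\le1$. Since $w_I$ fixes $X_I^\perp$, it acts on $X^t$ trivially or as a reflection.
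\end{proof}

\begin{prop}\label{p:refl}
If $Q\subset G$ is a $2$-subgroup, then the stabilizer $N$ of the subspace $Y=X^Q$ acts on $Y$ as a reflection group.
\end{prop}
\begin{proof}
We use induction on $\dim X$. Let $L$ be the pointwise stabilizer of $Y$. Enlarging $Q$, we may assume that it is Sylow in $L$; we may also assume $Q\ne1$. Let $R\subset N/L$ be generated by the elements acting on $Y$ as reflections.

We first show that $R$ has odd index. Let $Q'\supset Q$ be Sylow in $N$. Then $Q=Q'\cap L$ is normal in $Q'$, so it contains an involution $t$ central in $Q'$. By Lemma \ref{l:inv}, the inductive hypothesis applies to the action of $C_G(t)$ on $X^t$ and the subspace $Y=(X^t)^Q$. Hence $N\cap C_G(t)$, which contains $Q'$, maps into $R$.

The stabilizer in $N/L$ of an open chamber of $R$ is a complement to $R$, and so has odd order. It fixes some $v$ in the chamber, and therefore equals $N_v/L$. Thus $Q$ is Sylow in $N_v$. As $N_{G_v}(Q)\subset N_v$, it is Sylow in $G_v$. The Frattini argument gives $N_v=L\cdot N_{G_v}(Q)$. It remains to prove the following: \emph{the normalizer of a Sylow subgroup $Q$ of a finite reflection group acts trivially on $X^Q$.}

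We may assume that the group is irreducible and essential. The normalizer acts on $X^Q$ through a group of odd order, so there is nothing to prove if $\dim X^Q\le1$. This inequality holds if the group contains $-1$. It holds in type $D_n$ because of the even sign changes, in type $E_6$ because of the subgroup $D_5$, and in the dihedral types. Only the symmetric groups remain. There the orbits of $Q$ on $\{1,\dots,n\}$ have distinct sizes, so the normalizer preserves each orbit and acts trivially on $(\RR^n)^Q$.
\end{proof}

We return to an arbitrary $W$. Note that $\om$ is a $2$-flag exactly when, for each $i$, the Sylow subgroups of $K_i\cap N_\om$ have parabolic closure $K_i$. Deleting the first term of a $2$-flag leaves a $2$-flag.

\begin{cor}\label{c:refl}
Let $\om$ be a $2$-flag and $c$ a cell with $K_1\subset W_c$. Then $(W_c\cap N_\om)/(K_1\cap N_\om)$ acts faithfully on $(V_{W_c})^{K_1}$ as a reflection group. In particular, it is trivial or has even order.
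\end{cor}
\begin{proof}
We may assume $W=W_c$. The action is faithful because $K_1$ is the pointwise stabilizer of $V^{K_1}$. Use induction on $d$, the case $d=0$ being clear. For $\om'=(K_2\supset\cdots\supset K_d)$, the group $N_{\om'}$ acts on $V^{K_2}$ as a reflection group. The subspace $V^{K_1}\subset V^{K_2}$ is the fixed space of a $2$-subgroup of $N_{\om'}$, and its stabilizer in $N_{\om'}$ is $N_\om$. Apply Proposition \ref{p:refl}.
\end{proof}

\begin{defn}
A pair $(c,\om)$ as in Corollary \ref{c:refl} is \emph{free} if $W_c\cap N_\om\subset K_1$. For fixed $\om$, the polytopes $c^{K_1}$ with $(c,\om)$ free form a subcomplex $\Sigma_\om\subset\Sigma^{K_1}$, on which $G_\om=N_\om/(K_1\cap N_\om)$ acts freely. Put $Y_\om=\Sigma_\om/G_\om$.
\end{defn}

Thus $Y_\om$ has one cell, of dimension $\#J-\rk K_1$, for each spherical $J$ and each $W_J$-conjugacy class of flags $\om'$ in $W_J$ such that $\om'$ is $W$-conjugate to $\om$ and $(W_J,\om')$ is free. It is finite when $S$ is.

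\begin{prop}\label{p:asph}
The complex $Y_\om$ is a $K(\pi_\om,1)$. In particular, it is contractible if $W$ is finite.
\end{prop}
\begin{proof}
Let $R\subset G_\om$ be generated by the elements of finite order, so that $G_\om/R=\pi_\om$. It suffices to show that the components of $\Sigma_\om$ are contractible and that $R$ permutes them simply transitively. Both assertions pass to directed unions, so we may assume that $S$ is finite.

Let $\mathcal T\subset V^*$ be the interior of the Tits cone \cite[Appendix D]{D}. It is convex, and $W$ acts on it properly. It is partitioned into relatively open cones $\mathcal T_c$, indexed by the cells of $\Sigma$ with incidence reversed, and each point of $\mathcal T_c$ has stabilizer $W_c$.

The group $G_\om$ acts faithfully and properly on the convex manifold $X=\mathcal T^{K_1}$. By Corollary \ref{c:refl}, all point stabilizers are generated by reflections of $X$. Every element of finite order fixes a point, so $R$ is the group generated by the reflections in $G_\om$. The complement $X^\circ$ of their mirrors is the union of the $\mathcal T_c$ with $(c,\om)$ free. Its components are convex. They are permuted simply transitively by $R$, as is the case for any proper, faithful, smooth action on a connected manifold generated by reflections whose mirrors separate \cite[\S10.1]{D}.

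For $(c,\om)$ free, let $O_c$ be the intersection of $X$ with the open star of $\mathcal T_c$. These convex open sets cover $X^\circ$, and the polytopes $c^{K_1}$ cover $\Sigma_\om$. In either cover, a finite family has nonempty intersection exactly when the corresponding cells of $\Sigma$ do, and the intersection is then contractible. By the nerve theorem $\Sigma_\om\simeq X^\circ$, compatibly with the action of $G_\om$ on components.
\end{proof}

\section{The mod $2$ cohomology}\label{s:coh}

\subsection{Three complexes}
The complex $C(W)=\Hom_W(P,\FF_2)$ computes $\cohog{*}{W,\FF_2}$. It consists of the $W$-invariant functions on nests, and its differential $\delta$ sums over faces. We define subspaces
\[
E(W)\subset D(W)\subset C(W).
\]
A function lies in $E(W)$ if it depends only on the flag of the nest and vanishes unless this is a $2$-flag. It lies in $D(W)$ if it depends only on $c_1$ and the flag $(K_2\supset K_3\supset\cdots)$, and vanishes unless the latter is a $2$-flag.

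Thus $D(W)$ is the space of invariant functions on pairs $(c,\om)$, where $\om$ is a $2$-flag whose terms lie in $W_c$. Such a pair has degree $\dim c+\deg\om$. For $F\in D(W)$, the faces of level at least $2$ cancel in opposite pairs in $\delta F$. Hence $D(W)$ is a subcomplex, with
\begin{equation}\label{dD}
(\delta F)(c,\om)=\sum_fF(f,\om),
\end{equation}
where $f$ runs over the facets of $c$ whose stabilizers contain the terms of $\om$. On $E(W)$ all faces cancel in opposite pairs, and $\delta=0$.

We now split $D(W)$ by a Sylow argument in the spirit of the Brauer homomorphism. For a finite parabolic subgroup $L$ containing the terms of $\om$, let $L\om$ be the flag obtained by placing $L$ in front (the empty flag if $L=1$). Every flag has a unique expression of this form.

\begin{lemma}\label{l:sylow}
Let $\om$ be a $2$-flag in $W_c$ and put $G=W_c\cap N_\om$. Let $\Lambda(c,\om)$ be the set of $L$ such that $L\om$ is a $2$-flag and $(c,L\om)$ is free. Then $\Lambda(c,\om)$ consists of the parabolic closures of the Sylow subgroups of $G$. It is a single $G$-orbit, of odd cardinality.
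\end{lemma}
\begin{proof}
Let $Q$ be Sylow in $G$, with closure $L\subset W_c$. It contains a Sylow subgroup of the normal subgroup $K_1\cap N_\om$. So $L\supset K_1$, and $L\om$ is a $2$-flag. In the chain
\[
Q\subset L\cap G\subset N_G(L)=W_c\cap N_{L\om}\subset G
\]
all indices are odd. Corollary \ref{c:refl}, applied to $L\om$, shows that $(c,L\om)$ is free. Also, the orbit of $L$ has odd cardinality $[G:N_G(L)]$.

Conversely, let $L\in\Lambda(c,\om)$, and let $Q$ be Sylow in $N_G(L)=L\cap G$. Its closure is $L$, so $N_G(Q)\subset N_G(L)$. Being Sylow in its normalizer, $Q$ is Sylow in $G$. Sylow's theorem now gives transitivity.
\end{proof}

\begin{prop}\label{p:split}
There is an isomorphism of complexes
\[
\theta:\prod_{\eta}C^{*-\deg\eta}(Y_\eta,\FF_2)\longrightarrow D(W),
\]
where $\eta$ runs over the conjugacy classes of $2$-flags. It sends the constant $0$-cochain $1$ on $Y_\eta$ to the characteristic function in $E(W)$ of the class of $\eta$.
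\end{prop}
\begin{proof}
The source is the space of $W$-invariant functions $F$ on free pairs $(c,L\om)$, where such a pair has degree $\dim c+\deg\om$. Its differential sums over the facets $f$ of $c$ with $W_f\supset L$. Define
\[
(\theta F)(c,\om)=\sum_{L\in\Lambda(c,\om)}F(c,L\om).
\]
By Lemma \ref{l:sylow}, this sum equals any one of its terms, and $(c,L\om)\mapsto(c,\om)$ induces a bijection on $W$-orbits. So $\theta$ is bijective.

By \eqref{dD},
\[
(\delta\theta F)(c,\om)=\sum_L\ \sum_fF(f,L\om),
\]
where $L\om$ runs over the $2$-flags with $L\subset W_c$, and $f$ over the facets of $c$ with $(f,L\om)$ free. If $(c,L\om)$ is free, the inner sum is $(\delta F)(c,L\om)$. If it is not, the group $(W_c\cap N_{L\om})/(L\cap N_{L\om})$ has even order by Corollary \ref{c:refl}. This group permutes the facets in the inner sum freely and preserves $F$, so that sum is zero. Hence $\delta\theta=\theta\delta$.

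The vertices of the complexes $Y_\eta$ correspond to the pairs $(c,L\om)$ with $L\om$ a $2$-flag and $L=W_c$. This gives the last assertion.
\end{proof}

\subsection{Proof of Theorem \ref{th:coh}}
We show that $C(W)/D(W)$ is acyclic. Filter $C(W)$ by the subcomplexes of functions vanishing on all nests with $\dim c_1<p$. This filtration is finite in each degree. Deleting the first cell identifies the nests having $c_1=W_J$ with the nests of $(W_J,J)$, and their faces of level at least $2$ with faces for $(W_J,J)$. Therefore
\[
\gr^pC(W)=\prod_JC(W_J)[-p],\qquad \gr^pD(W)=\prod_JE(W_J)[-p],
\]
where $J$ runs over the spherical subsets with $p$ elements. It follows that
\begin{equation}\label{gr}
\gr^p\bigl(C(W)/D(W)\bigr)=\prod_J\bigl(C(W_J)/E(W_J)\bigr)[-p],
\end{equation}
and this is zero for $p=0$.

Suppose that, for every finite Coxeter group, $C/E$ has no cohomology in degrees less than $n$. This is true for $n=0$. By \eqref{gr}, for every Coxeter group, $C/D$ has no cohomology in degrees less than $n+1$. For a finite Coxeter group, $D/E$ is acyclic by Propositions \ref{p:asph} and \ref{p:split}. Hence the supposition holds for $n+1$. By induction, $D(W)\to C(W)$ is a quasi-isomorphism for every $W$.

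Propositions \ref{p:asph} and \ref{p:split} now give \eqref{main}. For a standard $2$-flag $\Ga$, the characteristic function of its class is $\chi_\Ga z_\Ga$ mod $2$, which pulls back under $\phi$ to $\e_\Ga$ mod $2$. If $W$ is finite, all $\pi_\om$ are trivial. \qed

\section{Computations}\label{s:ex}
In this section $S$ is finite. Write $p(G)=\sum_n\dim\cohog{n}{G,\FF_2}\,t^n$ and $q_r=t^r/(1-t^r)$.

\subsection{Method}
Repeating a term of $\om$ changes neither $N_\om$ nor the property of being a $2$-flag. Theorem \ref{th:coh} therefore gives the finite sum
\begin{equation}\label{series}
p(W)=\sum_\om p(\pi_\om)\,q_{\rk K_1}\cdots q_{\rk K_d},
\end{equation}
over the classes of $2$-flags without repetitions.

Call a finite parabolic subgroup \emph{$2$-cuspidal} if it is the parabolic closure of a $2$-subgroup. This means that it has no proper parabolic subgroup of odd index. By the cases listed in the proof of Proposition \ref{p:refl}, together with $[W(E_6):W(D_5)]=27$, the excluded irreducible factors are $E_6$, $I_2(m)$ with $m$ odd, and $A_r$ with $r+1$ not a power of $2$.

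For finite $W$, the $2$-flags can be listed recursively. Let $L$ be $2$-cuspidal, so that $G=N_W(L)/L$ is a reflection group on $V^L$. If $\overline Q\subset G$ is a $2$-subgroup and $Q$ is Sylow in its preimage, then $Q$ contains a Sylow subgroup of $L$, and $V^Q=(V^L)^{\overline Q}$. By comparing fixed spaces, we see that the ways of extending $(L)$ to the left to a $2$-flag correspond to the $2$-flags of $G$. Thus the generating polynomial $p_m(W)$, by degree, of the classes of $2$-flags with at most $m$ terms satisfies
\[
p_0(W)=1,\qquad p_m(W)=\sum_Lt^{m\rk L}\,p_{m-1}(N_W(L)/L),\qquad p(W)=\lim_{m\to\infty}p_m(W).
\]
Here $L$ runs over the classes of $2$-cuspidal subgroups, including $1$. The quotients $N_W(L)/L$ are described in \cite{H1}.

\subsection{Type $A_3$}
The nontrivial $L$ have types $A_1$, $A_1^2$, $A_3$, with quotients $A_1$, $A_1$, $1$. We recover the familiar series
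\[
p(W)=1+q_1+q_2+q_3+q_1q_2+q_2q_3=\frac{1-t^4}{(1-t)(1-t^2)(1-t^3)}.
\]

\subsection{Types $H_3$ and $H_4$}
In $H_3$ the nontrivial $L$ are $A_1$, $A_1^2$, $H_3$, with quotients $A_1^2$, $A_1$, $1$. Hence
\[
p(W)=(1+q_3)(1+q_1+q_2+2q_1q_2)=\frac{1+t^3}{(1-t)(1-t^2)(1-t^3)}.
\]
In $H_4$ they are $A_1$, $A_1^2$, $A_3$, $H_3$, $H_4$, with quotients $H_3$, $B_2$, $A_1$, $A_1$, $1$. Hence
\begin{align*}
p(W)&=(1+q_4)\bigl(1+q_1(1+q_2+q_3+2q_2q_3)+q_2(1+2q_3)+2q_3\bigr)\\
&=\frac{1+t^3-t^4+t^6}{(1-t)(1-t^2)(1-t^3)(1-t^4)}.
\end{align*}

\subsection{Even Coxeter groups}
Suppose that no label of the Coxeter diagram is odd. Then every $W_c$ contains an element acting by $-1$ on $V_{W_c}$, so $(c,\om)$ is free only if $W_c=K_1$. Each $Y_\om$ is a point, and the signs of the $2$-flags again give a basis of $\cohog{*}{W,\FF_2}$. In the right-angled case this basis is indexed by all standard flags, or equivalently by the monomials of the Stanley--Reisner ring, in agreement with \cite{DJ}.

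\subsection{Flags of rank one}
Let $\om=(\{s\},\dots,\{s\})$. A pair $(c,\om)$ is free exactly when $W_c$ has Sylow subgroup of order $2$, that is, has type $A_1$ or $I_2(m)$ with $m$ odd. So $Y_\om$ is the component of $s$ in the graph on $S$ formed by the edges with odd label, and $\pi_\om$ is the free group found by Brink \cite{Bri}. For instance, in type $\widetilde A_2$ every nonempty $2$-flag is conjugate to one of this kind, and \eqref{series} gives $p(W)=1+(1+t)q_1$. Thus the groups $\pi_\om$ cannot be omitted from \eqref{main}.

\subsection{Artin groups}
The nests with at most one term are the cells of the Salvetti complex $\Sal$, a free $W$-complex, and they span its chain complex inside $P$ (see \cite{DS,MSV}). The cochain complex of $\Sal/W$ is thus the direct factor of $D(W)$ given by the pairs $(c,\emptyset)$. By Proposition \ref{p:split} and Theorem \ref{th:coh}, the natural map
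\[
\cohog{n}{W,\FF_2}\longrightarrow\cohog{n}{\Sal/W,\FF_2}\cong\bigoplus_L\cohog{n-\rk L}{\pi_{(L)},\FF_2}
\]
is the projection of \eqref{main} onto the flags with at most one term. In particular, it is surjective. Here $L$ runs over the classes of $2$-cuspidal subgroups, and $L=1$ gives the empty flag.

Whenever $\Sal$ is aspherical, the target is the cohomology of the Artin group of $(W,S)$. Asphericity is the $K(\pi,1)$ conjecture, a proof of which for all finite $S$ has been announced in \cite{OA}; nothing above depends on it. In degree $2$, the mod $2$ homology of all Artin groups was computed by Akita and Liu \cite{AL}.

\end{document}
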